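\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Maintheorem}{Main Theorem}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hh}{\mathrm{HH}}
\newcommand{\hhh}{\mathrm{HHH}}
\newcommand{\ext}{\mathrm{Ext}}
\newcommand{\rhom}{\mathrm{RHom}}
\newcommand{\cab}{\mathrm{Cab}}
\newcommand{\hilb}{\mathrm{Hilb}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mg}{\mathsf{m}}
\newcommand{\spl}{\mathsf{s}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\id}{\mathbf{1}}

\title{\textbf{The Triply-Graded Homology of Negative and Colored Torus Links}}
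\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the triply graded homology of every torus link, positive or negative, with each component colored by an arbitrary exterior power. Negative torus links with more than one component are not parity, and for them the answer is new even without colors. We filter the complex by pieces with Cohen--Macaulay homology and show that the connecting maps vanish for reasons of support. We also determine the cohomology of every negative line bundle on the Hilbert scheme of points in the plane.
\end{abstract}

\tableofcontents

\section{Introduction}

The triply graded homology $\hhh$ of Khovanov and Rozansky \cite{KR08,Kho07} categorifies the HOMFLY polynomial. It extends to links whose components are colored by exterior powers $\Lambda^k$ \cite{MSV11,WW17}. Torus links are the basic test for both theories, and they are the source of the connections with Hilbert schemes and $q,t$-combinatorics. We work over $\C$ with unreduced homology, and write $\PP$ for its Poincar\'e series.

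\subsection{Background}

A braid gives a complex of bimodules over a polynomial ring $R$. Applying Hochschild (co)homology to each term and taking cohomology gives $\hhh$, with Hochschild, cohomological and internal gradings $A,T,Q$. A link is \emph{parity} if all its $T$-degrees have the same parity. The following is known about torus links.
\begin{itemize}
\item The positive links $T(m,n)$ are parity, and their series satisfy a recursion \cite{EH19,Hog17,Mel22,HM19}.
\item The recursion allows one component to be colored, by a symmetric power \cite{HM19} or an exterior power \cite{Con23,Con25}; see \cite{Xu26} for explicit two-strand formulas. The positive Hopf link with two exterior colors is treated in \cite{HRW21b}.
\item Negative torus \emph{knots} follow by inverting the gradings. For negative links, Li computed $T(3,-3)$ \cite{Li22} and the three lowest $T$-degrees of any negative braid \cite{Li25}. The series of $T(2,-n)$ is recorded in \cite{Li25}.
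\end{itemize}
Two problems remain.
\begin{itemize}
\item As stressed in \cite{Li25}, $T(m,-n)$ is not parity when $\gcd(m,n)>1$, so the exact sequences behind the recursion need not split. The complex of a mirror image is the $R$-linear dual of the original complex \cite{GHMN19}. Using this requires the Ext modules of $\hhh(T(m,n))$, which its Poincar\'e series does not determine.
\item The recursion carries a single projector, so it does not apply to links with several colored components.
\end{itemize}
We solve both problems with one filtration.

\subsection{Main Results}

Put $q=Q^2$, $t=T^2Q^{-2}$ and $a=AQ^{-2}$. For binary words with equally many ones, let $p(\emptyset,\emptyset)=1$ and
\begin{equation}\label{rec}
\begin{aligned}
p(v1,w1)&=(q^{|v|}+a)\,p(v,w), & p(v1,w0)&=p(1v,w),\\
p(v0,w0)&=q^{-|v|}\big(p(1v,1w)+t\,p(0v,0w)\big),\qquad & p(v0,w1)&=p(v,1w),
\end{aligned}
\end{equation}
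where $|v|$ is the number of ones. These are the rules of \cite{HM19} with $q$ and $t$ exchanged. On the pairs used below they terminate and give elements of $\mathbb N[q^{\pm1},t,a]$.

Fix coprime $m,n\ge1$ and positive integers $k_1,\dots,k_d$ with sum $K$. For a composition $\alpha=(\alpha_1,\dots,\alpha_\ell)$ put
\[u_\alpha=10^{\alpha_\ell-1}\cdots10^{\alpha_1-1},\qquad \bar u_\alpha=0^{\alpha_\ell-1}1\cdots0^{\alpha_1-1}1 .\]
If $\alpha$ has sum $K$, put $p_\alpha=p\big(u_\alpha0^{K(m-1)},\,\bar u_\alpha0^{K(n-1)}\big)$.

An \emph{array} is a sequence of sets $A_1,\dots,A_d$ with $|A_c|=k_c$ such that each union $A_1\cup\dots\cup A_c$ is an interval $\{1,\dots,\ell_c\}$. Its \emph{length} is $\ell=\ell_d$. Its \emph{type} $\nu$ and \emph{content} $\alpha$ are given by $\nu_c=\ell_c-\ell_{c-1}$, with $\ell_0=0$, and $\alpha_j=\#\{c: j\in A_c\}$. When all $k_c=1$, arrays are set partitions of $\{1,\dots,d\}$. Define
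\begin{equation}\label{Pl}
P_\ell(q,t,a)=\sum_{\text{arrays of length }\ell}(t/q)^{K-\ell}\;q^{-\sum_j(j-1)\alpha_j}\;p_\alpha\;\prod_{c=1}^d\frac{q^{\binom{\nu_c}2}}{(1-q)(1-q^2)\cdots(1-q^{\nu_c})} .
\end{equation}

\begin{Maintheorem}
Color the $d$ components of $T(dm,\pm dn)$ by $\Lambda^{k_1},\dots,\Lambda^{k_d}$. Up to overall monomials,
\[\PP\big(T(dm,dn)\big)=\sum_\ell P_\ell(q,t,a),\qquad
\PP\big(T(dm,-dn)\big)=\sum_\ell(-T)^{-\ell}P_\ell(q^{-1},t^{-1},a^{-1}).\]
\end{Maintheorem}

The two formulas are Theorems \ref{thmpos} and \ref{thmneg}. Every summand has nonnegative coefficients when expanded as a Laurent series in $q$. In particular positive torus links are parity for all exterior colorings. For negative links the parity of a class is determined by $\ell$.

\begin{example}\label{ex33}
For uncolored $T(3,3)$, the series $P_1,P_2,P_3$ are $q^{-3}\frac{1+a}{1-q}$ times
\[t^2(q+t+a),\qquad \frac{t(1+2q)(q+a)}{1-q},\qquad \frac{(q+a)(q^2+a)}{(1-q)^2}.\]
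The reduced series of $T(3,-3)$ is therefore
\[\frac{(1+aq^{-1})(1+aq^{-2})}{(1-q)^2}+T^{-1}\frac{a(1+2q^{-1})(1+aq^{-1})}{1-q}+T^{-2}a(1+aq^{-1})+T^{-4}a^2q .\]
The last term, $A^2Q^{-2}T^{-4}$, is the class found in \cite[Theorem 4.2]{Li25}.
\end{example}

\subsubsection{Applications}

The proof gives $\ell$ an intrinsic meaning. This bears on the problem of finding the module structure of torus link homology \cite[Problem 1.12]{HM19}.

\begin{corollary}\label{corcm}
Let $H$ be the homology of uncolored $T(dm,dn)$, as a module over $\C[x]=\C[x_1,\dots,x_d]$ with one variable per component. For $1\le \ell\le d$, the module $\ext^{d-\ell}(H,\C[x])$ is Cohen--Macaulay of dimension $\ell$, with series $(-1)^\ell P_\ell(q^{-1},t^{-1},a^{-1})$ up to a monomial. The other Ext modules vanish, and the universal coefficient spectral sequence converging to $\hhh(T(dm,-dn))$ degenerates.
\end{corollary}

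The link $T(n,rn)$ corresponds to the line bundle $\OO(r)$ on $\hilb^n=\hilb^n(\C^2)$, where $\OO(1)$ is the determinant of the tautological bundle \cite{GH22}. For $r\ge0$ this bundle has no higher cohomology, and its sections are known \cite{Hai01,Hai02}. A second argument with supports, independent of the Main Theorem, handles the negative powers. Here $q,t$ are the weights of the two coordinates of $\C^2$, and $\mathrm{Log}$ is the plethystic logarithm in $q,t,z$.

\begin{theorem}\label{thmhilb}
Let $r\ge1$ and give $H^i(\hilb^n,\OO(-r))$ the parity $i+rn$. As a vector space graded by $n,i,q,t$, the sum $\bigoplus_{n,i}H^i(\hilb^n,\OO(-r))$ is the free supercommutative algebra on $\bigoplus_{b\ge1}H^{b-1}(\hilb^b,\OO(-r))$. The generators are given by
\[\sum_{b\ge1}(-1)^{b-1+rb}z^b\,\mathrm{ch}\,H^{b-1}(\hilb^b,\OO(-r))
=\mathrm{Log}\sum_\lambda\prod_{\square\in\lambda}\frac{(-1)^r z\,(q^{\mathrm{arm}}t^{\mathrm{leg}})^{-r}}{(1-q^{\mathrm{arm}+1}t^{-\mathrm{leg}})(1-q^{-\mathrm{arm}}t^{\mathrm{leg}+1})},\]
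where $\lambda$ runs over all partitions.
\end{theorem}

\subsection{Outline}

\begin{itemize}
\item Section \ref{secprelim} fixes conventions and recalls the diagrams of \cite{HM19}.
\item Section \ref{secthick} treats diagrams with one thick edge to which every strand is attached. Their homology is a free module, with rank given by \eqref{rec}. Conners \cite{Con23} found a $y$-ified recursion of this shape. We work without $y$-ification and carry freeness through the induction.
\item Section \ref{secpos} filters a colored torus link by such diagrams, one component at a time.
\item Section \ref{secneg} shows that the dual filtration has no cancellation.
\item Section \ref{sechilb} proves Theorem \ref{thmhilb}, and Appendix \ref{app} contains two bimodule computations.
\end{itemize}

\section{Preliminaries}\label{secprelim}

\subsection{Notation}

\begin{itemize}
\item Diagrams point upward. In $XY$ the diagram $X$ is on top of $Y$, and in $X\sqcup Y$ it is to the left of $Y$. At a positive crossing the strand moving right is over. The writhe is denoted by $e$.
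\item The variables $x_i$ have degree $q$, and $TX$ is $X$ moved up one cohomological degree. A polynomial in front of a complex denotes a direct sum of shifts. We write $[j]=1+q+\dots+q^{j-1}$.
\item $X$ is \emph{built from} $X_1,\dots,X_s$, in this order, if there are exact triangles $F_{j-1}\to F_j\to X_j$ with $F_0=0$ and $F_s\simeq X$. Exact functors preserve such descriptions. By the octahedral axiom they can be substituted into one another.
\end{itemize}

\subsection{Diagrammatics}

An edge labelled $\ell$ carries the ring $\sym_\ell$ of symmetric polynomials in $\ell$ variables. Edges labelled $1$ are \emph{thin}, and edges labelled $0$ are erased. The merge $(k,\ell)\to(k+\ell)$ and the split $(k+\ell)\to(k,\ell)$ are both given by $\sym_k\otimes\sym_\ell$, regarded as a bimodule with no grading shift. Let $\mg_\ell$ merge $\ell$ thin edges, let $\spl_\ell$ be the opposite split, and put $B_\ell=\spl_\ell\mg_\ell$. This is the Soergel bimodule of the longest element of $S_\ell$.

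For $0\le i\le\min(k,\ell)$ let $W_i=W_i^+W_i^-$, where
\[W_i^-:(k,\ell)\to(k,\ell-i,i)\to(k+\ell-i,i),\qquad W_i^+:(k+\ell-i,i)\to(\ell,k-i,i)\to(\ell,k).\]
The positive and negative crossings $(k,\ell)\to(\ell,k)$ are the Rickard complexes
\begin{equation}\label{rickard}
\Theta_{k,\ell}=\big[W_0\to\cdots\to T^iq^{\binom i2}W_i\to\cdots\big],\qquad
\Theta_{\ell,k}^{-1}=q^{-k\ell}\big[\cdots\to T^{-i}q^{\binom{i+1}2}W_i\to\cdots\to W_0\big].
\end{equation}
We use the following relations, which hold up to homotopy \cite[\S2]{HRW21a}, \cite{HRW21b}. In those papers a merge carries the shift $Q^{-k\ell}$, and the crossing is $Q^{-k\ell}\Theta_{k,\ell}$.
\begin{enumerate}[(D1)]
\item Merges and splits are associative, and $\mg_\ell\spl_\ell\cong[\ell]!\,\id$.
\item Crossings satisfy the braid relations, and merges and splits slide over and under strands. We call these moves \emph{isotopies}.
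\item A crossing of sign $\pm$ between the two legs $k,\ell$ of a merge or split can be replaced by the shift $q^{\pm k\ell}$. Thus $\mg_\ell\,g\simeq q^{e(g)}\mg_\ell$ and $g\,\spl_\ell\simeq q^{e(g)}\spl_\ell$ for a thin braid $g$.
\item The actions of a symmetric polynomial on a strand before and after a crossing are homotopic.
\end{enumerate}

A diagram is \emph{layered} if its strands are divided into ordered layers, with the higher layer over at every crossing of two different layers. Layers can be moved independently. Hence, up to isotopy, a layered diagram is determined by its individual layers and by the order in which they meet the bottom and the top.

\subsection{Closure Results}

Let $X$ be a complex whose bottom and top labels agree and have sum $N$. Let $R$ be the tensor product of the rings on its bottom edges. We form $\hh(X)$ by applying $\mathrm{Tor}^{R\otimes R}_*(R,-)$ termwise, and $\hhh(X)$ is its cohomology. An element of $\mathrm{Tor}_j$ of internal degree $q^s$ has weight $a^{N-j}q^{s-j}$. For thin strands this is the usual grading of Hochschild cohomology. For a colored braid, $\hhh$ is an invariant of the closure up to an overall shift \cite{WW17}.

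The ring of every edge of a diagram acts on its homology. By (D4) this action is constant along strands. We need four facts, of which the last three concern thin strands.
\begin{enumerate}[(C1)]
\item $\hh(XY)\cong\hh(YX)$, naturally in $X$ and $Y$.
\item $\hhh\big((Y\sqcup\id)\,\sigma_{N-1}\,(Z\sqcup\id)\big)\cong T\,\hhh(YZ)$ over $\C[x_1,\dots,x_{N-1}]$, for $Y,Z$ on $N-1$ strands. The same holds on the left with $\sigma_1$ \cite{Kho07}.
\item $\hhh\big((Y\sqcup\id)(\id\sqcup B_{\ell+1})(Z\sqcup\id)\big)\cong(q^\ell+a)\,\hhh\big(Y(\id\sqcup B_\ell)Z\big)\otimes\C[x_N]$.
\item For a bounded complex $X$ of Soergel bimodules, $\hh(X)$ consists of free $R$-modules of finite rank, and $\hh(X^\vee)\cong\mathrm{Hom}_R(\hh(X),R)$ up to an overall shift \cite[Theorem 1.11]{GHMN19}. The duality $\vee$ reverses composition, inverts braids and fixes $B_\ell$ up to shift.
\end{enumerate}
To see (C3), resolve $B_{\ell+1}$ by the Koszul complex on the differences between the elementary symmetric polynomials in its bottom and top variables. Closing the last strand turns these into $f_j+x_Nf_{j-1}$ for $1\le j\le \ell+1$. Here the $f_j$ are the corresponding differences for $B_\ell$, and $f_0=f_{\ell+1}=0$. A triangular change of basis gives the sequence $f_1,\dots,f_\ell,0$, whose last entry has degree $q^{\ell+1}$. This proves (C3).

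\subsection{Review of \cite{HM19}}

Let $v,w$ be binary words with $\ell$ ones each, and with $b$ and $c$ zeros respectively. Let $X$ be a diagram with $\ell$ thin inputs and $\ell$ thin outputs. The diagram $D(v,w;X)$ has $N=b+c+\ell$ thin strands in three layers:
\begin{itemize}
\item the upper layer consists of $c$ parallel strands $\sR$, which move right;
\item the middle layer is $X$;
\item the lower layer consists of $b$ parallel strands $\sL$, which move left.
\end{itemize}
The bottom reads $\sR^c\,v$, with the zeros of $v$ standing for $\sL$. The top reads $\sL^b\,w$, with the zeros of $w$ standing for $\sR$. Ones stand for the middle layer. Put $D(v,w)=D(v,w;B_\ell)$.

The following are the moves of Hogancamp and Mellit. On $j$ strands let $\kappa=\sigma_{j-1}\cdots\sigma_1$ and $\kappa'=\sigma_1\cdots\sigma_{j-1}$.

\begin{lemma}\label{moves}
In each line, isotopies and one move \textup{(C2)} turn the first diagram into the second.
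\begin{enumerate}[(a)]
\item $D(v1,w0;X)$ and $D(1v,w;X\kappa)$.
\item $D(v0,w1;X)$ and $D(v,1w;\kappa'X)$.
\item $D(v0,w0;X)$ and $D(1v,1w;\kappa'(X\sqcup\id)\kappa)$.
\item $D(0v,0w;X)$ and $D(1v,1w;\id\sqcup X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the diagram is layered, we may choose the order in which strands move. In (a) and (c), let the last $\sR$ move first, to position $N$. In (b) and (c), let the last $\sL$ finish its motion last. Then $\sigma_{N-1}$ occurs once, and we remove it. In (a) this joins the last $\sR$ to the last input of $X$. In (b) it joins the last output of $X$ to the last $\sL$. In (c) it joins the last $\sR$ to the last $\sL$, to the right of $X$.

In each case the new strand passes over every $\sL$ and under every $\sR$ that it meets, so it belongs to the middle layer. It passes over the inputs and under the outputs of $X$ that it meets. This gives $\kappa$ and $\kappa'$.

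In (d), let the first $\sL$ move first, to position $1$, and let the first $\sR$ finish its motion last. Removing the single $\sigma_1$ gives a strand that passes under the $\sR$'s, to the left of $X$, and over the $\sL$'s.
\end{proof}

\section{Diagrams with One Thick Edge}\label{secthick}

Let $D$ be a braid on $N$ thin strands into which one box $B_\ell$ has been inserted. Outside the box, the closure of $D$ consists of $\ell$ arcs and possibly some circles. Call $D$ \emph{anchored} if there are no circles. Then $R$ acts on $\hhh(D)$ through the \emph{arc ring}, the polynomial ring with one variable per arc. Put
\[\langle D\rangle=q^{-e(D)}(q/T)^{N-\ell}(1-q)^\ell\,\PP(D).\]
This is unchanged by isotopies, by (C2), and by absorbing crossings into the box with (D3).

\begin{prop}\label{anchored}
If $D(v,w)$ is anchored, then $\hhh(D(v,w))$ is free of finite rank over the arc ring, and $\langle D(v,w)\rangle=p(v,w)\in\mathbb N[q^{\pm1},t,a]$. In particular its $T$-degrees are congruent to $N-\ell$ modulo $2$.
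\end{prop}

\begin{proof}
We induct on $N$, and then on the number of zeros at the end of the first word. If $\ell=0$ the diagram is empty. Otherwise consider the last letters of the two words. If both are $1$, slide the box to the far right and apply (C3). If they differ, apply Lemma \ref{moves}(a) or (b) and absorb $\kappa$ or $\kappa'$. The new diagrams are anchored, and we obtain three of the rules \eqref{rec}.

It remains to treat $D(v0,w0)$ with $\ell\ge1$. By Lemma \ref{moves}(c) we may replace it by
\[D'=D\big(1v,1w;\kappa'(B_\ell\sqcup\id)\kappa\big).\]
Put $D^+=D(1v,1w)$ and $D^0=D(1v,1w;\id\sqcup B_\ell)$. Both are anchored and have writhe $e(D')-2\ell$. Induction applies to $D^+$. It also applies to $D^0$ through Lemma \ref{moves}(d).

The middle layer of $D'$ is isotopic to $(\id\sqcup\spl_\ell)\Theta_{\ell,1}\Theta_{1,\ell}(\id\sqcup\mg_\ell)$. Lemma \ref{wrap} therefore gives
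\begin{equation}\label{threeterm}
D'\simeq q^{\ell-1}\big[\,qD^+\xrightarrow{\,x_0-x_0'\,}TD^+\longrightarrow T^2D^0\,\big].
\end{equation}
Here $x_0,\dots,x_\ell$ are the variables on the inputs of the middle layer, and $x_0'$ is the variable on its first output. The arc ring of $D^+$ is $\C[x_0,\dots,x_\ell]$. That of $D'$ and $D^0$ is $\C[x_1,\dots,x_\ell]$.

The arc of $D^+$ that leaves the first output ends at some input $j$, so $x_0'$ acts on homology as $x_j$. We have $j\ne0$, since otherwise $D'$ would contain a circle. Hence $x_0-x_0'$ is injective on the free module $\hhh(D^+)$, and its cokernel is free over $\C[x_1,\dots,x_\ell]$. The first two terms of \eqref{threeterm} thus have homology with series $q^{\ell-1}T(1-q)\PP(D^+)$.

The boxes of $D^+$ and $D^0$ differ in size by one, so this homology has the same parity as that of $T^2D^0$. The long exact sequence breaks into short exact sequences. Therefore $\hhh(D')$ is free, and
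\[\PP(D')=q^{\ell-1}\big(T(1-q)\PP(D^+)+T^2\PP(D^0)\big).\]
Equivalently $\langle D'\rangle=q^{-\ell}(\langle D^+\rangle+t\langle D^0\rangle)$, which is the remaining rule.
\end{proof}

\section{Positive Torus Links}\label{secpos}

The braid $D(0^m,0^n)$, in which $n$ strands cross over $m$ strands, closes to the knot $T(m,n)$. Let $X$ be a complex whose bottom and top labels form the same sequence, with sum $K$. Replace each strand of the braid by a flat ribbon with these labels, and insert $X$ at the bottom of the leftmost ribbon. Call the result $\cab(X)$. The colored link $T(dm,dn)$ is the closure of $\cab(\id_{(k_d,\dots,k_1)})$. From now on $N=K(m+n)$.

A diagram $Y$ can be slid all the way around the knot, using (D2) and (C1). This gives an isomorphism
\begin{equation}\label{slide}
\hhh(\cab(XY))\cong\hhh(\cab(YX)),
\end{equation}
natural in the complex $X$. In particular it respects the actions of the rings on the boundary of $X$.

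\subsection{The Patterns $E_\alpha$}

For a binary word $u$, let $\rho_u^{\pm}$ be the permutation braid that moves the ones to the far left, keeping the order of the ones and of the zeros. The zeros pass over the ones in $\rho^+_u$ and under them in $\rho_u^-$. For a composition $\alpha$ with $\ell$ parts put
\[\gamma_\alpha=\rho^-_{u_\alpha}(\rho^+_{\bar u_\alpha})^{-1},\qquad E_\alpha=(\mg_\ell\sqcup\id)\,\gamma_\alpha\,(\spl_\ell\sqcup\id).\]
These patterns are modelled on Mellit's braids \cite{Mel21} for the compositional Hall--Littlewood functions of \cite{HMZ12}.

We number the $\ell$ blocks of $u_\alpha$ and $\bar u_\alpha$, and the legs of $\mg_\ell$, from \emph{right to left}. A zero in block $j$ precedes $j-1$ ones in $u_\alpha$ and $j$ ones in $\bar u_\alpha$. All crossings of $\gamma_\alpha$ are negative, so
\begin{equation}\label{writhe}
e(\gamma_\alpha)=-\sum_j(2j-1)(\alpha_j-1).
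\end{equation}

\begin{lemma}\label{basic}
If $\alpha$ has sum $K$, then $\hhh(\cab(E_\alpha))$ is free of finite rank over $\sym_\ell$, with series
\[q^{K^2mn+e(\gamma_\alpha)}\,(T/q)^{N-\ell}\,p_\alpha/(1-q)^\ell .\]
\end{lemma}

\begin{proof}
By \eqref{slide} we may replace $E_\alpha$ by $(\rho^+_{\bar u_\alpha})^{-1}(B_\ell\sqcup\id)\rho^-_{u_\alpha}$. Its cable $D$ has $N$ thin strands and writhe $K^2mn+e(\gamma_\alpha)$. A strand that enters this pattern at a zero of $u_\alpha$ leaves it one position further left. Every strand therefore reaches the box eventually, so $D$ is anchored.

Slide $\rho^-_{u_\alpha}$ backward to the bottom of the first $\sL$-ribbon. Slide $(\rho^+_{\bar u_\alpha})^{-1}(B_\ell\sqcup\id)$ forward to the top of the first $\sR$-ribbon. The $\ell$ strands that lead into the box now pass under the other $\sR$'s, make an $\ell$-cabled curl at the far left, and pass over the other $\sL$'s.

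The curl is a partial closure of $D(0^\ell,0^\ell)$. By the left-hand version of Lemma \ref{moves}(c), $\ell$ moves (C2) replace it by a braid on these $\ell$ strands, which the box absorbs. What remains is layered, and it is $D(u_\alpha0^{K(m-1)},\bar u_\alpha0^{K(n-1)})$. Proposition \ref{anchored} gives $\langle D\rangle=p_\alpha$ and freeness over the arc ring. The arc ring is free of finite rank over $\sym_\ell$.
\end{proof}

\subsection{Adding a Component}

The key observation is that $\id_{(k,\ell)}\simeq\Theta_{k,\ell}^{-1}\Theta_{k,\ell}$, and that we may expand only the second factor by \eqref{rickard}. Thus
\begin{equation}\label{key}
\id_{(k,\ell)}\text{ is built from the complexes }T^iq^{\binom i2}\big(\Theta_{k,\ell}^{-1}W_i^+\big)W_i^-,\text{ in order of decreasing }i.
\end{equation}
We apply this to each new component and the thick edge created by the earlier ones.

Let $\nu$ be the type of an array. Put $\ell_c=\nu_1+\dots+\nu_c$ and $i_c=k_c-\nu_c$. Types are exactly the sequences with $0\le i_c\le\min(k_c,\ell_{c-1})$. Starting from empty diagrams $U_0,V_0$, define
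\[V_c=(W_{i_c}^-\sqcup\id)(\id_{k_c}\sqcup V_{c-1}),\qquad
U_c=T^{i_c}q^{\binom{i_c}2}(\id_{k_c}\sqcup U_{c-1})(\Theta^{-1}_{k_c,\ell_{c-1}}W_{i_c}^+\sqcup\id).\]
Then $V_c$ goes from $(k_c,\dots,k_1)$ to $(\ell_c,i_c,\dots,i_1)$, and $U_c$ goes back. Write $U_\nu=U_d$ and $V_\nu=V_d$. Insert \eqref{key} between $\id_{k_c}\sqcup U_{c-1}$ and $\id_{k_c}\sqcup V_{c-1}$, for $c=1,\dots,d$ in turn. This proves the following.

\begin{lemma}\label{filtration}
$\id_{(k_d,\dots,k_1)}$ is built from the complexes $U_\nu V_\nu$, in increasing lexicographic order of $\nu$.
\end{lemma}

By \eqref{slide} we may study $V_\nu U_\nu$ instead. If the bottom and top labels of $\Gamma$ begin with $\ell$, put
\[\Phi_{k,i}(\Gamma)=T^iq^{\binom i2}(W_i^-\sqcup\id)(\id_k\sqcup\Gamma)(\Theta_{k,\ell}^{-1}W_i^+\sqcup\id).\]
This is an exact functor, and $V_\nu U_\nu=\Phi_{k_d,i_d}\cdots\Phi_{k_1,i_1}(E_\emptyset)$.

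Let $\approx$ be the equivalence relation generated by homotopy equivalence and by $(\id_\ell\sqcup Y)\Gamma\approx\Gamma(\id_\ell\sqcup Y)$ for diagrams $Y$. The functors $\Phi_{k,i}$ preserve $\approx$. By \eqref{slide}, equivalent complexes give isomorphic $\sym_\ell$-modules $\hhh(\cab(\Gamma))$.

The next lemma is a categorical form of the Pieri rule for Hall--Littlewood functions.

\begin{lemma}\label{pieri}
Let $\alpha$ have $\ell$ parts and let $0\le i\le\min(k,\ell)$. For $I\subseteq\{1,\dots,\ell\}$ of size $i$, let $\alpha(I)$ be obtained by adding $1$ to the parts indexed by $I$ and appending $k-i$ parts equal to $1$. Put $s(I)=\sum_{j\in I}(j-1)$. Then
\[[i]!\,[\ell-i]!\,[k-i]!\;\Phi_{k,i}(E_\alpha)\]
is built from complexes equivalent to shifts of the $E_{\alpha(I)}$. The shifts belonging to $I$ add up to
\[[i]!\,[\ell-i]!\;T^iq^{s(I)-\ell(k-i)}.\]
\end{lemma}

\begin{proof}
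$(1)$ The diagram $\Phi_{k,i}(E_\alpha)$ contains $\mg_\ell$ followed by the split $(\ell)\to(\ell-i,i)$. By (D1), $[i]![\ell-i]!$ copies of this composite form $(\mg_{\ell-i}\sqcup\mg_i)B_\ell$. Let $\eta_I$ be the negative permutation braid that moves the legs in $I$ to the last $i$ positions, under the other legs, keeping the order within both groups.

Every negative permutation braid is uniquely some $\eta_I$ followed by negative permutation braids on the two groups. By Lemma \ref{standard} and (D3), $(\mg_{\ell-i}\sqcup\mg_i)B_\ell$ is built from shifts of the complexes $(\mg_{\ell-i}\sqcup\mg_i)\eta_I$. For each $I$ the shifts add up to $q^{i(\ell-i)}[i]![\ell-i]!$.

$(2)$ Substitute one of these pieces. Use $\approx$ to move $\mg_i$ from the top of the diagram to the bottom. Use the factor $[k-i]!$ to insert $\mg_{k-i}\spl_{k-i}$ on the edge of $W_i^+$ labelled $k-i$. Slide the merges up and the splits down through $\Theta_{k,\ell}^{-1}$. We get a thin braid between $\spl_{k+\ell-i}\sqcup\id$ and $\mg_{k+\ell-i}\sqcup\id$.

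This braid begins with $k-i$ legs of the split moving left over the other $\ell$. By (D3) these crossings contribute $q^{-\ell(k-i)}$. There remain $k-i$ vertical strands on the left, and a braid $\delta$ with two layers. The upper layer of $\delta$ consists of $i$ parallel strands, which go from positions $\ell+1,\dots,\ell+i$ to positions $1,\dots,i$, counted from the left. Its lower layer is $(\eta_I\sqcup\id)\gamma_\alpha$.

$(3)$ Let $\alpha'$ consist of the first $\ell$ parts of $\alpha(I)$. We claim that
\begin{equation}\label{delta}
\delta=g\,h^{-1}\gamma_{\alpha'}\,h .
\end{equation}
Here $g$ acts on the first $\ell$ strands and moves the legs in $I$ to the far left, over the others. The braid $h$ acts on the remaining strands, which correspond to the zeros of $\bar u_{\alpha'}$. It moves the first $i$ of them to the right, over the others, to the places of the first zeros of the blocks $j\in I$. Both braids keep the moving strands in order.

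For $j\in I$, the first letter of block $j$ is $0$ in $\bar u_{\alpha'}$ and $1$ in $u_{\alpha'}$. The strand of $\gamma_{\alpha'}$ through this letter is therefore over at all its crossings, in both factors. These $i$ strands form an upper layer in the right side of \eqref{delta}, and this layer agrees with that of $\delta$.

Delete this layer. Then $g$ and $h$ become trivial, and we are left with $h^{-1}\rho^-_{u'}(\rho^+_{\bar u_\alpha})^{-1}$. Here $u'$ is $u_\alpha$ with the ones of the blocks in $I$ changed to zeros. Now $h^{-1}\rho^-_{u'}$ and $(\eta_I\sqcup\id)\rho^-_{u_\alpha}$ have the same endpoints, and each consists of three layers of parallel strands. From highest to lowest these are the ones of $u_\alpha$ outside $I$, the ones in $I$, and the zeros. The two braids are thus equal, which proves \eqref{delta}.

$(4)$ Remove $h^{\pm1}$ by $\approx$, and absorb $g$ into the merge. Together with the $k-i$ vertical strands, $\gamma_{\alpha'}$ forms $\gamma_{\alpha(I)}$. So we obtain $q^{e(g)}E_{\alpha(I)}$, where $e(g)=s(I)-i(\ell-1)+\binom i2$. The total exponent of $q$ is
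\[\tbinom i2+i(\ell-i)-\ell(k-i)+e(g)=s(I)-\ell(k-i).\qedhere\]
\end{proof}

\subsection{The Homology}

Let $P_\nu$ be the part of the sum \eqref{Pl} over arrays of type $\nu$.

\begin{prop}\label{pieces}
Let $\ell=\sum_c\nu_c$. Then $\hhh(\cab(V_\nu U_\nu))$ is free of finite rank over $\sym_\ell$, with series $q^{K^2mn}(T/q)^{N-K}P_\nu$.
\end{prop}

\begin{proof}
For a composition $\alpha$ of $k_1+\dots+k_c$ with $\ell_c$ parts, let
\[M_c(\alpha)=\hhh\big(\cab(\Phi_{k_d,i_d}\cdots\Phi_{k_{c+1},i_{c+1}}E_\alpha)\big).\]
We show by descending induction on $c$ that $M_c(\alpha)$ is free of finite rank over $\sym_\ell$, in $T$-degrees congruent to $N-\ell+i_{c+1}+\dots+i_d$ modulo $2$. For $c=d$ this is Lemma \ref{basic}.

For the step from $c$ to $c-1$, apply Lemma \ref{pieri}. All its pieces give homology of the same parity, so all connecting maps vanish. Thus a direct sum of shifts of $M_{c-1}(\alpha)$ is free, and hence $M_{c-1}(\alpha)$ is free. Moreover
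\[\PP\big(M_{c-1}(\alpha)\big)=\frac{T^{i_c}q^{-\ell_{c-1}\nu_c}}{[\nu_c]!}\sum_{|I|=i_c}q^{s(I)}\,\PP\big(M_c(\alpha(I))\big).\]

We want $M_0(\emptyset)$. The successive choices $I_1,\dots,I_d$ correspond to arrays of type $\nu$, by $A_c=I_c\cup\{\ell_{c-1}+1,\dots,\ell_c\}$. The final composition is the content $\alpha$. Put $s=\sum_j(j-1)(\alpha_j-1)$. Then, using \eqref{writhe},
\[\sum_cs(I_c)=s,\qquad\sum_ci_c=K-\ell,\qquad\sum_c\ell_{c-1}\nu_c=\tbinom\ell2-\sum_c\tbinom{\nu_c}2,\qquad e(\gamma_\alpha)=-2s-(K-\ell).\]
Since $s+\binom\ell2=\sum_j(j-1)\alpha_j$, substituting Lemma \ref{basic} gives the stated series.
\end{proof}

\begin{maintheorem}\label{thmpos}
The colored link $T(dm,dn)$ has Poincar\'e series $\sum_\ell P_\ell(q,t,a)$, up to a monomial.
\end{maintheorem}

\begin{proof}
Combine Lemma \ref{filtration}, \eqref{slide} and Proposition \ref{pieces}. Every piece lies in $T$-degrees congruent to $N-K$ modulo $2$, so the connecting maps vanish.
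\end{proof}

\section{Negative Torus Links}\label{secneg}

To apply (C4) we pass to thin strands. Let $R=\C[x_1,\dots,x_N]$, let $\mg=\mg_{k_d}\sqcup\dots\sqcup\mg_{k_1}$, and let $\spl$ be the opposite split. Put
\[C=\cab(\spl\,\mg),\qquad C_\nu=\cab(\spl\,U_\nu V_\nu\,\mg),\qquad H_\nu=\hhh(C_\nu).\]
By sliding and (D1), $\hhh(C)$ and $\hhh(C^\vee)$ consist, up to shift, of $\prod_c[k_c]!$ copies of the colored homologies of $T(dm,dn)$ and $T(dm,-dn)$. By Lemma \ref{filtration}, $C$ is built from the $C_\nu$ in lexicographic order.

By (D4), $R$ acts on $H_\nu$ through the $K$ variables of the leftmost ribbon. We divide these into groups $X_d,\dots,X_1$ of sizes $k_d,\dots,k_1$, and regard the support of $H_\nu$ as a subset of $\C^K$.

\begin{lemma}\label{support}
Let $\ell=\sum_c\nu_c$.
\begin{enumerate}[(1)]
\item $H_\nu$ is a Cohen--Macaulay $R$-module of dimension $\ell$.
\item At any point of its support, at most $\nu_c$ entries of $X_c$ lie outside $X_1\cup\dots\cup X_{c-1}$.
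\item If $\nu'$ precedes $\nu$, no irreducible component of $\mathrm{Supp}\,H_\nu$ lies in $\mathrm{Supp}\,H_{\nu'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ Let $\sym_\ell$ act on the thick edge at the top of $V_\nu$. By \eqref{slide} and (D1), $H_\nu\cong\prod_c[k_c]!\,\hhh(\cab(V_\nu U_\nu))$ as $\sym_\ell$-modules. This is free of finite rank by Proposition \ref{pieces}. So $H_\nu$ is a graded module over $R\otimes\sym_\ell$ that is finite over each factor. Its depth and dimension can be computed over either factor, and both equal $\ell$.

$(2)$ The rings of all edges of $C_\nu$ generate a commutative subalgebra of $\mathrm{End}_R(H_\nu)$, which is finite over $R$. A point of the support lifts to a point of this algebra. The lift assigns to every edge a multiset of complex numbers whose size is the label. Multisets add at merges and splits, and by (D4) they are constant along strands.

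The edge labelled $k_c$ at the bottom of $V_\nu$ carries $X_c$. So does the corresponding edge at the top of $U_\nu$, as one sees by following it around the knot. By induction on $c$, the entries on the thick edge at the top of $V_c$ lie in $X_1\cup\dots\cup X_c$. The edge labelled $i_c$ splits off from the thick edge at the top of $V_{c-1}$. It then merges, in $W_{i_c}^+$, into the strand that carries $X_c$. Hence at least $i_c=k_c-\nu_c$ entries of $X_c$ lie in $X_1\cup\dots\cup X_{c-1}$.

$(3)$ By (1), every component has dimension $\ell$, so its general point has at least $\ell$ distinct coordinates. By (2), at this point exactly $\nu_c$ entries of $X_c$ lie outside the earlier groups, for every $c$. Since $\nu'_c<\nu_c$ for some $c$, the point is not in $\mathrm{Supp}\,H_{\nu'}$.
\end{proof}

Condition (3) replaces parity. It is the condition that defines the pretty clean filtrations of \cite{HP06}.

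\begin{lemma}\label{dual}
Let $G$ be a bounded complex of finitely generated graded $R$-modules, built from $G_1,\dots,G_s$. Suppose that each $H(G_j)$ is Cohen--Macaulay of dimension $d_j$, and that no component of its support lies in the support of $H(G_i)$ for $i<j$. Then the cohomology of $G^*=\rhom_R(G,R)$ has a filtration with subquotients
\[T^{N-d_j}\,\ext_R^{N-d_j}(H(G_j),R).\]
\end{lemma}

\begin{proof}
The module $\ext^i_R(H(G_j),R)$ vanishes unless $i=N-d_j$. In that degree it is Cohen--Macaulay, with the same support as $H(G_j)$. Hence the displayed module is $H(G_j^*)$, and its associated primes are the components of that support.

The triangle $F_{j-1}\to F_j\to G_j$ dualizes to $G_j^*\to F_j^*\to F_{j-1}^*$. Consider the image of the connecting map $H(F_{j-1}^*)\to H(G_j^*)$. It is supported in $\bigcup_{i<j}\mathrm{Supp}\,H(G_i)$. But the support of a nonzero submodule of $H(G_j^*)$ contains a component of $\mathrm{Supp}\,H(G_j)$. So the connecting map is zero.
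\end{proof}

\begin{maintheorem}\label{thmneg}
The colored link $T(dm,-dn)$ has Poincar\'e series $\sum_\ell(-T)^{-\ell}P_\ell(q^{-1},t^{-1},a^{-1})$, up to a monomial.
\end{maintheorem}

\begin{proof}
By (C4), $\hh(C^\vee)$ is $\hh(C)^*$ up to shift. By Lemmas \ref{support} and \ref{dual}, its cohomology is filtered by the modules $T^{N-\ell}\ext_R^{N-\ell}(H_\nu,R)$, where $\ell=\sum_c\nu_c$.

Let $M$ be Cohen--Macaulay of dimension $\ell$, with series $f(q,T,a)$. Dualizing a free resolution shows that $\ext^{N-\ell}_R(M,R)$ has series $(-1)^\ell q^{-N}f(q^{-1},T^{-1},a^{-1})$. The series of $H_\nu$ is $\prod_c[k_c]!\,P_\nu$ times a monomial independent of $\nu$. Finally, inverting $q$ changes $\prod_c[k_c]!$ only by a monomial, so we may sum over $\nu$ and cancel this factor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corcm}]
Here all $k_c=1$. By the proof of Theorem \ref{thmpos}, $H$ has a filtration with subquotients $H_\nu$ in lexicographic order. Apply Lemma \ref{dual} over $\C[x]$ to the module $H$ itself, treating $T$ as an auxiliary grading. It shows that $\ext^{d-\ell}(H,\C[x])$ is filtered by the modules $\ext^{d-\ell}(H_\nu,\C[x])$ with $\sum_c\nu_c=\ell$. These are Cohen--Macaulay of dimension $\ell$ and have the stated total series. The second page of the spectral sequence thus has the same series as its limit, so all differentials vanish.
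\end{proof}

\section{Negative Line Bundles}\label{sechilb}

For a nonempty finite set $B$, let $S_B=\C[x_i,y_i:i\in B]$ and $J_B=\bigcap_{i\ne j\in B}(x_i-x_j,y_i-y_j)$. We omit the subscript when $B=\{1,\dots,n\}$. We use the following results of Haiman \cite{Hai01,Hai02}; see also \cite{Sca15}. Throughout, $k\ge0$.
\begin{enumerate}[(H1)]
\item $J^k$ is a free module over $\C[y_1,\dots,y_n]$.
\item The blowup $\mathcal X$ of $\mathrm{Spec}\,S$ along $J$ is Gorenstein, with dualizing sheaf $\mathcal L^{-1}$, where $\mathcal L=J\OO_{\mathcal X}$. Its quotient by the symmetric group is $\hilb^n$, and $\OO(1)$ pulls back to $\mathcal L\otimes\mathrm{sgn}$.
\item $R\Gamma(\mathcal X,\mathcal L^k)=J^k$.
\item The equivariant Euler characteristic of $\OO(-r)$ is $(-1)^{rn}$ times the coefficient of $z^n$ in the sum over $\lambda$ in Theorem \ref{thmhilb}.
\end{enumerate}

Write $S_B=\bar S_B\otimes\C[x,y]$, where $\bar S_B$ is generated by differences and $(x,y)$ is the center of mass. Then $J_B^k=\bar J_B^k\otimes\C[x,y]$. By (H1), $\bar J_B^k$ has depth at least $|B|-1$ over a ring of dimension $2|B|-2$. So $J_B^k$ has projective dimension at most $|B|-1$. Put
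\[\Omega_B=\ext^{|B|-1}_{S_B}(J_B^k,S_B).\]
For a set partition $\pi$ of $\{1,\dots,n\}$ with $|\pi|$ blocks, the ideal $J_\pi^k=\bigotimes_{B\in\pi}J_B^k$ contains $J^k$. By the K\"unneth formula, $\ext_S^{n-|\pi|}(J_\pi^k,S)=\bigotimes_{B\in\pi}\Omega_B$, and the higher Ext modules vanish.

\begin{prop}\label{extJ}
The module $\Omega_B$ is supported on the locus where all points of $B$ coincide. For every $i$, the inclusions $J^k\subseteq J_\pi^k$ induce an isomorphism
\[\varphi^i:\bigoplus_{|\pi|=n-i}\ \bigotimes_{B\in\pi}\Omega_B\longrightarrow\ext_S^i(J^k,S).\]
\end{prop}

\begin{proof}
We induct on $n$, the case $n=1$ being clear. Take a configuration of $n$ points that are not all equal, and let $\tau$ be the partition that records which points coincide. Near this configuration $J^k=J_\tau^k$, so $\ext^{n-1}$ vanishes there. This gives the claim about supports. Near the same configuration only the partitions $\pi$ refining $\tau$ contribute, and $\varphi$ is the tensor product of the corresponding maps for the blocks of $\tau$. It is an isomorphism there by induction.

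Now factor out $\C[x,y]$ and work over $\bar S$. This ring has dimension $2s$, where $s=n-1$. Let $\mathfrak m$ be its homogeneous maximal ideal, and write $\varphi^i:M^i\to E^i$. We have shown that the kernel and cokernel of $\varphi^i$ have finite length. The map $\varphi^s$ is the identity, and both sides vanish for $i>s$.

Let $i<s$. By induction, each $\Omega_B$ occurring in $M^i$ is a finite-length $\bar S_B$-module tensored with $\C[x,y]$. So $M^i$ is Cohen--Macaulay of dimension $2(s-i)\ge2$. It follows that $\varphi^i$ is injective, that its cokernel is $H^0_{\mathfrak m}(E^i)$, and that $H^j_{\mathfrak m}(E^i)=H^j_{\mathfrak m}(M^i)$ for $j\ge2$. The last group vanishes unless $i+j=2s-i$, which is greater than $s$.

Consider the spectral sequence
\[H^j_{\mathfrak m}(E^i)\ \Longrightarrow\ H_{\mathfrak m}^{i+j}\big(\rhom(\bar J^k,\bar S)\big).\]
By local duality the limit is the graded dual of $\bar J^k$, placed in degree $2s$. For $i<s$, no differential enters $H^0_{\mathfrak m}(E^i)$. The differentials that leave it land in groups with $j\ge2$ and total degree $i+1\le s$, and these vanish. So $H^0_{\mathfrak m}(E^i)$ survives to the limit. Since $i<2s$, it is zero, and $\varphi^i$ is onto.
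\end{proof}

\begin{proof}[Proof of Theorem \ref{thmhilb}]
Take $k=r-1$. Grothendieck duality, (H2) and (H3) give $R\Gamma(\mathcal X,\mathcal L^{-r})=\rhom_S(J^{k},S)$. This identification is equivariant for the torus and the symmetric group. Indeed, $\mathcal L^{-1}$ and the relative dualizing sheaf are both canonically trivial over the locus of distinct points, on which every unit is constant. Hence $H^i(\hilb^n,\OO(-r))$ is the space of invariants in $\ext^i_S(J^k,S)\otimes\mathrm{sgn}^r$.

Take invariants in Proposition \ref{extJ}. A block of size $b$ contributes the invariants in $\Omega_B\otimes\mathrm{sgn}^r$, which form $H^{b-1}(\hilb^b,\OO(-r))$. Exchanging two blocks of size $b$ introduces the Koszul sign $(-1)^{b-1}$, and the sign $(-1)^{rb}$ from $\mathrm{sgn}^r$. This gives the free supercommutative algebra in the statement. Its supercharacter is the plethystic exponential of the supercharacter of its generators, so (H4) gives the formula.
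\end{proof}

\appendix
\section{Two Bimodule Computations}\label{app}

Both lemmas below are known in other forms: compare \cite{HRW21a,Con23} for the first and \cite{LW14} for the second. We include proofs to fix the grading shifts.

\begin{lemma}\label{wrap}
Let $\ell\ge1$ and let $W$ be the diagram $(1,\ell)\to(\ell+1)\to(1,\ell)$. Let $x,x'$ be the variables on its lower and upper thin edges. Then
\[\Theta_{\ell,1}\Theta_{1,\ell}\simeq q^{\ell-1}\big[\,qW\xrightarrow{x-x'}TW\longrightarrow T^2\id\,\big].\]
\end{lemma}

\begin{proof}
Write $\Theta=\Theta_{1,\ell}$. By \eqref{rickard},
\[\Theta_{\ell,1}=[W_0\to TW_1],\qquad\Theta^{-1}=[T^{-1}q^{1-\ell}W_1\to q^{-\ell}W_0].\]
By (D3), $W_0\Theta\simeq q^\ell W$. So $\Theta^{-1}\Theta\simeq\id$ gives a triangle $W\to\id\to T^{-1}q^{1-\ell}W_1\Theta$. That is, $W_1\Theta\simeq q^{\ell-1}[W\to T\id]$. Substituting into $\Theta_{\ell,1}\Theta$ gives a complex with the stated terms.

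This complex is invertible, so its ring of degree zero endomorphisms up to homotopy is $\C$. If either differential were zero, it would be a sum of two noncontractible complexes. Hence both are nonzero. The bimodule $W$ is a quotient ring of the tensor product of its two boundary rings, so a map out of $W$ is determined by the image of $1$. The second differential is therefore a multiple of the projection $W\to\id$. The first is multiplication by a linear form in the kernel of this projection, and such forms are multiples of $x-x'$.
\end{proof}

\begin{lemma}\label{standard}
$B_\ell$ is built from the complexes $q^{\binom\ell2}\eta$, where $\eta$ runs once over the negative permutation braids on $\ell$ strands.
\end{lemma}

\begin{proof}
Let $W^{(j)}$ be the diagram $(j,1)\to(j+1)\to(j,1)$. Expand the first factor of $\Theta_{1,j}\Theta_{1,j}^{-1}\simeq\id$. This gives a triangle $\id\to q^{-j}W^{(j)}\to W_1\Theta_{1,j}^{-1}$. Let $\mg'$ and $\spl'$ be the merge and split between $(j-1,1)$ and $(j)$. By (D2) and (D3),
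\[W_1\Theta_{1,j}^{-1}\simeq q^{1-j}(\mg'\sqcup\id)(\id_{j-1}\sqcup\sigma^{-1})(\spl'\sqcup\id).\]
We also have $\spl'\mg_j=W^{(j-1)}(\mg_{j-1}\sqcup\id)$. By induction on $j$, it follows that $W^{(j)}(\mg_j\sqcup\id)$ is built from the complexes
\[q^j(\mg_j\sqcup\id)\,\sigma_j^{-1}\cdots\sigma_r^{-1},\qquad1\le r\le j+1,\]
where the product is empty for $r=j+1$. Composing with $\spl_j\sqcup\id$ shows that $B_{j+1}$ is built from the complexes $q^j(B_j\sqcup\id)\sigma_j^{-1}\cdots\sigma_r^{-1}$. These braids lift the minimal coset representatives of $S_j$ in $S_{j+1}$. A second induction on $j$ finishes the proof.
\end{proof}

\end{document}
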